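\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{lemma}[Theorem]{Lemma}
\newtheorem{corollary}[Theorem]{Corollary}
\newtheorem{remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ms}{\mathbf{M}}
\newcommand{\I}{\mathbf{I}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}

\title{\bf Stable Contractible Closed Geodesics for Generic Metrics on
Manifolds Without a Polynomial Isoperimetric Inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small\noindent{\bf Abstract:} Let $M$ be a closed manifold whose
fundamental group has a Dehn function that is not polynomially
bounded. We prove that a $C^\infty$-generic Riemannian metric on $M$
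has infinitely many geometrically distinct contractible closed
geodesics, each a local minimizer of length. This applies to torus
bundles with hyperbolic monodromy, which also carry metrics with no
contractible closed geodesic at all. The main step is a closing lemma
valid on every closed manifold: after a $C^r$-small conformal change,
a given loop of length $L$ can be deformed to a stable closed geodesic
or a point by a homotopy of area $O(L^{r+4})$. The same method gives
compact stable minimal cycles of higher dimension in the universal
cover.

\medskip\noindent{\bf Key words:} contractible closed geodesic,
generic metric, Dehn function, closing lemma, minimal cycle.

\noindent 2020 Mathematics Subject Classification: 53C22, 58E10,
20F65, 49Q05}

\section{Introduction and main results}

Let $M$ be a closed connected smooth manifold of dimension $n\geq2$
with universal cover $X$. A Riemannian metric $g$ on $M$ lifts to a
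periodic metric on $X$, and we look for nonconstant solutions of
\begin{equation}\label{geo}
\nabla_{\dot\gamma}\dot\gamma=0,\qquad \gamma:\R/\Z\to X .
\end{equation}
Their projections are the contractible closed geodesics of $(M,g)$.

By a loop we mean a Lipschitz map $\R/\Z\to M$. Let $\ell_g(c)$ be the
length of a loop $c$. If $c$ is contractible, let $\A_g(c)$ be the
infimum of the areas of the Lipschitz discs that it bounds. Fix a
smooth metric $g_0$ and put
$$F(L)=\sup\{\A_{g_0}(c):\ c\ \mbox{contractible},\ \ell_{g_0}(c)\leq L\}.$$
The following conditions do not depend on $g_0$.
\begin{description}
\item{$(\mathbf{D}_r)$.} $\limsup_{L\to\infty}F(L)/L^{r+4}=\infty$.
Here $r\geq2$ is an integer.
\item{$(\mathbf{D}_\infty)$.} $F$ is not bounded above by a polynomial.
\item{$(\mathbf{L})$.} There is $\beta\geq1$ such that every
contractible loop $c$ is homotopic to a constant through loops of
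$g_0$-length at most $\beta(\ell_{g_0}(c)+1)$.
\end{description}

The Filling Theorem \cite{Br} says that $F$ and the Dehn function
$\delta$ of $\pi_1(M)$ satisfy $F(L)\leq C\delta(CL+C)+CL+C$, and the
same inequality with $F$ and $\delta$ exchanged. So the first two
conditions concern only the group. For example, let $M_A$ be the torus
bundle over the circle with monodromy $A\in GL(n-1,\Z)$. By \cite{BG},
its Dehn function is exponential if $A$ has an eigenvalue off the unit
circle. Otherwise it has degree $c+1$, where $c$ is the size of the
largest Jordan block of $A$.

Closed geodesics are nonconstant and need not be prime. We call one
\emph{stable} if it minimizes length among all uniformly close loops.
Two are \emph{geometrically distinct} if their images in $M$ differ.
Let $N_g(L)$ be the number of geometrically distinct stable
contractible closed geodesics of length at most $L$. Let $\G^r$ be the
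Baire space of $C^r$ metrics on $M$ with the $C^r$ topology. A
property is \emph{generic} if it holds on a residual subset.

\begin{Theorem}\label{main}
Let $2\leq r\leq\infty$ and assume $(\mathbf{D}_r)$. The metrics with
a stable contractible closed geodesic contain an open dense subset of
$\G^r$, and a generic $g\in\G^r$ has infinitely many geometrically
distinct ones. If $(\mathbf{L})$ also holds, then a generic
$g\in\G^r$ satisfies:
\begin{description}
\item{(1).} $\limsup_{L\to\infty}\log N_g(L)/\log L=\infty$, if
$r=\infty$;
\item{(2).} $\limsup_{L\to\infty}L^{-1}\log N_g(L)>0$, if $r<\infty$
and $\limsup_{L\to\infty}L^{-1}\log F(L)>0$.
\end{description}
\end{Theorem}

Genericity cannot be dropped, even in dimension three.

\begin{corollary}\label{sol}
Suppose that $A$ has an eigenvalue off the unit circle. The smooth
metrics on $M_A$ without contractible closed geodesics form a nonempty
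nowhere dense subset of $\G^\infty$, and all conclusions of Theorem
\ref{main} hold on $M_A$.
\end{corollary}

There is an analogue in dimension $2\leq k\leq n-1$. We call a nonzero
compactly supported integral $k$-cycle $T$ in $X$ \emph{stable} for
$g$ if $\spt T$ has an open neighbourhood $O$ such that
$\Ms_g(T)\leq\Ms_g(T+\partial S)$ for every integral current $S$ with
compact support in $O$. Here $\Ms_g$ is the mass. For smooth $g$, the
support of such a cycle is a minimal submanifold outside a closed set
of dimension at most $k-2$ \cite{Al}. Let $F_k(V)$ be the supremum of
the filling volumes of compactly supported integral $k$-cycles of mass
at most $V$ in $(X,g_0)$.

\begin{Theorem}\label{cycles}
Suppose that $H_k(X;\Z)=0$ and that $F_k$ is not bounded above by a
polynomial. Then, for generic $g\in\G^\infty$, $X$ contains stable
$k$-cycles with connected supports of arbitrarily large diameter.
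\end{Theorem}

Compact quotients of $\mathrm{Sol}_{2k+1}$ satisfy these hypotheses,
although the homogeneous metric has no stable $k$-cycle (Remark
\ref{example}).

When $M$ is not aspherical, the Lyusternik--Fet minimax argument
solves (\ref{geo}) for every metric. When $M$ is aspherical, topology
gives no such solution, and in negative curvature there is none. Gromov
discovered that solutions can nevertheless be forced by the complexity
of $\pi_1(M)$: if its word problem is unsolvable, every metric has
infinitely many stable contractible closed geodesics (see
\cite{Gr,Na,We}). His argument applies whenever the Dehn function
exceeds every exponential. Nabutovsky \cite{Na} found groups for which
the number of contractible closed geodesics grows exponentially. These
arguments rest on loops which cannot be contracted without a large
increase of length. They work for all metrics at once, and so give
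nothing on $M_A$. For generic metrics, infinitely many closed geodesics
were obtained under various topological hypotheses by Ballmann,
Thorbergsson and Ziller \cite{BTZ}, Rademacher \cite{Ra}, Shelukhin and
Zhang \cite{SZ}, and Contreras and Mazzucchelli \cite{CM}. Those
theorems count geodesics in all homotopy classes and provide no
contractible one on an aspherical manifold. To our knowledge, it has
remained open whether the fundamental group can force a solution of
(\ref{geo}) for generic smooth metrics without forcing one for all
metrics.

Theorem \ref{main} shows that it can. For generic metrics, the
threshold in Gromov's theorem drops from superexponential to
superpolynomial, and Corollary \ref{sol} shows that no such drop occurs
for all metrics. We do not know whether the exponent $r+4$ is optimal,
and we prove nothing about generic smooth metrics on tori. The generic
existence of infinitely many closed geodesics on an arbitrary closed
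manifold, recorded as open in \cite{CM}, is not settled here. Theorem
\ref{main} reduces it to groups with polynomially bounded Dehn
function.

The proof has two steps. We first minimize length plus a very small
multiple of homotopy area, as in Ekeland's principle \cite{Ek}.
Starting from a loop that is hard to fill, we obtain an almost
minimizer with an extremely small error. This loop misses a suitable
wall of codimension two by a distance of order $1/L$. We then raise
the metric near the wall by an amount of order $L^{-r}$, which is
enough to trap a true minimizer. The wall is chosen by an averaging
argument of Federer--Fleming type \cite{FF}. The use of a polynomially
small bump against a much smaller error goes back to Mather's work on
Liouville invariant circles \cite{Ma}. Penalized minimization of
currents was used by White \cite{Wh} for a different purpose.

Section 2 introduces the penalized problems and Section 3 constructs
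the walls. The two closing lemmas are proved in Section 4, and the main
results in Section 5. A standard density estimate is proved in the
Appendix.

\medskip\noindent{\bf Notation.} In Sections 2--4 we fix a smooth
metric $g$ and an integer $r\geq2$. Lengths, areas, masses and balls
without a subscript refer to $g$. Functions and metrics on $M$ are
identified with their lifts to $X$. The letters $C,C_1,\dots$ denote
constants $\geq1$ depending only on $g$, $r$ and $k$. We write
$d_\infty$ for the uniform distance between loops, $\mathcal{H}^j$ for
Hausdorff measure, and $\|T\|$ for the mass measure of a current. Our
reference for currents is \cite{Fe}.

\section{A penalized minimization problem}

For loops $c,c'$, let $\Delta(c,c')\in[0,\infty]$ be the infimum of the
areas of Lipschitz homotopies between them. It is symmetric and
satisfies the triangle inequality. If $c'$ is constant and $c$ is
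contractible, then $\Delta(c,c')=\A(c)$. By the area formula, a
Lipschitz homotopy with $\mathcal{H}^2$-null image has area zero.
Interpolating along short geodesics, we find $\rho_1>0$ such that
\begin{equation}\label{near}
\Delta(c,c')\leq C\,d_\infty(c,c')\,(\ell(c)+\ell(c'))
\quad\mbox{if }d_\infty(c,c')\leq\rho_1 .
\end{equation}

\begin{lemma}\label{exloop}
Let $g'\in\G^2$ and $\mu>0$, let $\psi:M\to M$ be Lipschitz, and let
$c$ be a loop. The functional
$\gamma\mapsto\ell_{g'}(\gamma)+\mu\Delta(\psi\circ\gamma,\psi\circ c)$
attains its minimum at a loop of constant $g'$-speed.
\end{lemma}

\noindent{\bf Proof.} A nonconstant loop can be written as
$\gamma=\bar\gamma\circ\sigma$, where $\bar\gamma$ has constant speed
and $\sigma:[0,1]\to[0,1]$ is Lipschitz, nondecreasing and onto. Linear
interpolation between $\sigma$ and the identity gives
$\Delta(\psi\circ\gamma,\psi\circ\bar\gamma)=0$. Hence the functional
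takes the same value at $\gamma$ and $\bar\gamma$. It is finite at $c$,
so a minimizing sequence of constant speed loops has a subsequence
converging uniformly to a loop. Along it the first term is lower
semicontinuous, and the second converges by (\ref{near}). The limit,
reparametrized, is the required minimizer. \hfill$\Box$

\medskip

Let $\I_j$ be the group of locally integral $j$-currents in $X$ with
finite mass and finite boundary mass. For a cycle $T\in\I_k$ put
$$\Fill(T)=\inf\{\Ms(S):\ S\in\I_{k+1},\ \partial S=T\}.$$
If $T$ has compact support, so does a minimizing filling, by the
monotonicity formula. Thus $\Fill$ is the usual filling volume. In
statements about currents we always assume $2\leq k\leq n-1$.

\begin{lemma}\label{excycle}
Let $g'\in\G^2$ and $\mu>0$, let $\psi:X\to X$ be proper and Lipschitz,
and let $T_0\in\I_k$ be a cycle. Then $\Ms_{g'}(T)+\mu\Ms(R)$ attains
its minimum on
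$$\{(T,R)\in\I_k\times\I_{k+1}:\ \partial T=0,\ \partial R=\psi_\#(T-T_0)\}.$$
\end{lemma}

\noindent{\bf Proof.} The pair $(T_0,0)$ is admissible. Along a
minimizing sequence the masses of $T$, $R$ and $\partial R$ are
bounded, so the Federer--Fleming compactness theorem gives a weakly
convergent subsequence with locally integral limits. The map $\psi_\#$
is continuous along weakly convergent sequences of cycles of bounded
mass, so the limit is admissible. Mass is lower semicontinuous, and the
claim follows. \hfill$\Box$

\medskip

The next lemma is proved in the Appendix.

\begin{lemma}\label{density}
There are $\theta,\rho_2\in(0,1]$, depending only on $g$ and $k$, with
the following property. Suppose that $\frac12\Ms\leq\Ms_{g'}\leq2\Ms$
on $\I_k$, and that a cycle $T\in\I_k$ satisfies
\begin{equation}\label{almost}
\Ms_{g'}(T)\leq\Ms_{g'}(T+\partial S)+\Ms(S)\quad\mbox{for all }S\in\I_{k+1}.
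\end{equation}
Then $\|T\|(B(x,\varrho))\geq\theta\varrho^k$ for $x\in\spt T$ and
$0<\varrho\leq\rho_2$. In particular, $\spt T$ is compact.
\end{lemma}

\section{A retraction method}

In this section $1\leq k\leq n-1$; the case $k=1$ will be used for
loops. Embed $M$ in a Euclidean space. Choose $\rho>0$ so that the
nearest point projection $P$ onto $M$ is smooth near the closed
$\rho$-neighbourhood $M_\rho$ of $M$. Choose points
$p_1,\dots,p_\nu\in M$, with $\nu\geq k+2$, and smooth functions
$\phi_i:M\to[0,1]$ such that
$$\max_i\phi_i\equiv1,\qquad \phi_i(x)=0\ \mbox{ if }|x-p_i|\geq\rho .$$
For $t\in[0,\frac14]^\nu$ put $f_i=\phi_i+t_i$. For each multi-index
$\alpha=(i_0<\dots<i_{k+1})$ define
$$\Phi_{\alpha,t}=(f_{i_1}-f_{i_0},\dots,f_{i_{k+1}}-f_{i_0}):M\to\R^{k+1},
\qquad h_t=\min_\alpha|\Phi_{\alpha,t}|_\infty .$$
The \emph{wall} is the set $\{h_t=0\}$, where $k+2$ of the functions
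$f_i$ agree. The functions $h_t$ have a common Lipschitz constant
$\Lambda\geq1$. Fix
$$0<\kappa<\min\{\nu^{-k-2}(32\Lambda)^{-k-1},\ \rho_1,\ \rho_2\},$$
omitting $\rho_2$ when $k=1$. Note that $\kappa<\frac14$.

\begin{lemma}\label{avoid}
If $s>0$ and $E\subset M$ is covered by at most $\kappa s^{-k-1}$
closed balls of radius $s$, then there is $t$ such that $h_t>3s$ on
$E$.
\end{lemma}

\noindent{\bf Proof.} Choose $t$ uniformly at random. Fix a multi-index
$\alpha$ and the centre $x$ of one of the balls. Given $t_{i_0}$, the
inequality $|\Phi_{\alpha,t}(x)|_\infty\leq4\Lambda s$ confines each of
$t_{i_1},\dots,t_{i_{k+1}}$ to an interval of length $8\Lambda s$. So it
has probability at most $(32\Lambda s)^{k+1}$. Summed over $\alpha$ and
$x$, these probabilities give at most
$\kappa\nu^{k+2}(32\Lambda)^{k+1}<1$. Hence for some $t$ we have
$h_t>4\Lambda s$ at all centres, and then $h_t>3\Lambda s\geq3s$ on
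$E$. \hfill$\Box$

\medskip

Away from the wall, $M$ can be deformed into a $k$-dimensional set.

\begin{lemma}\label{retract}
For every $t$ and $0<s\leq\frac14$ there is a map
$H:[0,1]\times M\to M$ with $H(0,\cdot)=\mathrm{id}$ such that:
\begin{description}
\item{(1).} $H$ is $C$-Lipschitz in the first variable and
$(C/s)$-Lipschitz in the second;
\item{(2).} $\psi=H(1,\cdot)$ maps $\{h_t\geq s\}$ into an
$\mathcal{H}^{k+1}$-null set.
\end{description}
\end{lemma}

\noindent{\bf Proof.} Put
$$w_i=\big(f_i-\max_jf_j+s\big)_+,\qquad w=\sum_iw_i,\qquad
y(x)=\sum_i\frac{w_i(x)}{w(x)}\,p_i .$$
The $w_i$ are $C$-Lipschitz, $w\geq s$ and $w_i\leq w$. So $y$ is
$(C/s)$-Lipschitz. If $w_i(x)>0$, then $f_i(x)>1-s\geq\frac34$, whence
$\phi_i(x)>0$ and $|x-p_i|<\rho$. Therefore $|y(x)-x|<\rho$, and
$$H(\tau,x)=P\big((1-\tau)x+\tau y(x)\big)$$
is well defined and satisfies (1).

If $k+2$ of the numbers $w_i(x)$ are positive, the corresponding
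$f_i(x)$ differ from each other by less than $s$, so $h_t(x)<s$. Thus
$y$ maps $\{h_t\geq s\}$ into a finite union of simplices of dimension
at most $k$. Since $P$ is smooth, (2) follows. \hfill$\Box$

\medskip

For $k=1$, the homotopy $H(\tau,c(\cdot))$ gives, for every loop $c$,
\begin{equation}\label{sweep}
\Delta(c,\psi\circ c)\leq C_1s^{-1}\ell(c).
\end{equation}
For $k\geq2$ we lift $H$ to a homotopy of $X$ starting at the identity,
and keep the names $H$ and $\psi$. The lift moves points by a bounded
distance, so it is proper. By (1) and the homotopy formula, for
$S\in\I_{k+1}$ and cycles $T\in\I_k$,
\begin{equation}\label{sweepk}
\Ms(\psi_\#S)\leq C_1s^{-k-1}\Ms(S),\qquad
\Fill(T-\psi_\#T)\leq C_1s^{-k}\Ms(T).
\end{equation}
The constant $C_1$ is independent of $s$ and $t$.

\begin{lemma}\label{bump}
For every $t$, $0<s\leq\frac14$ and $0<\epsilon\leq1$ there is a smooth
function $W\geq0$ on $M$ with $\|W\|_{C^r}\leq\epsilon$ and
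$e^{kW}\leq\frac32$, such that
$$W=0\ \mbox{ on }\{h_t\geq3s\},\qquad
W\geq\lambda:=C_2^{-1}\epsilon s^r\ \mbox{ on }\{h_t\leq2s\}.$$
\end{lemma}

\noindent{\bf Proof.} Let $\chi:\R^{k+1}\to[0,1]$ be smooth, equal to
$1$ on $[-2,2]^{k+1}$ and supported in $(-3,3)^{k+1}$. Take
$W=\lambda\sum_\alpha\chi(\Phi_{\alpha,t}/s)$. The derivatives of
$\Phi_{\alpha,t}$ do not depend on $t$, so
$\|W\|_{C^r}\leq C\lambda s^{-r}$. It suffices to take $C_2$ large.
\hfill$\Box$

\section{Local minimizers of perturbed functionals}

The two closing lemmas below need no assumption on $\pi_1(M)$.

\begin{lemma}\label{close}
Let $0<\epsilon\leq1$ and $L\geq1$, and let $c_1,\dots,c_m$ be loops of
length at most $L$. There are a smooth function $W$ with
$\|W\|_{C^r}\leq\epsilon$ and a $C^0$-open set $\mathcal{U}\subset\G^2$
containing $e^{2W}g$ with the following property. For each
$g'\in\mathcal{U}$ there are loops $\gamma_1,\dots,\gamma_m$, each
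constant or a stable closed geodesic of $g'$, such that
$$\ell_{g'}(\gamma_j)\leq2L,\qquad
\Delta(\gamma_j,c_j)\leq C_3\,\epsilon^{-1}m^{r+2}L^{r+4}.$$
\end{lemma}

\noindent{\bf Proof.} We use Section 3 with $k=1$ and set
$$s=\frac{\kappa}{2mL},\qquad \lambda=\frac{\epsilon s^r}{C_2},\qquad
D=\frac{5C_1L}{s},\qquad \mu=\frac{\lambda s}{3\Lambda D}.$$
These numbers are fixed before the wall is chosen.

\medskip\noindent{\bf Step 1.} We replace each $c_j$ by an almost
minimizer. By Lemma \ref{exloop}, the functional
$\ell(\cdot)+\mu\Delta(\cdot,c_j)$ has a minimizer $b_j$. Comparison
with $c_j$ gives $\ell(b_j)\leq L$ and $\Delta(b_j,c_j)\leq L/\mu$. By
the triangle inequality,
\begin{equation}\label{ek}
\ell(b_j)\leq\ell(\gamma)+\mu\Delta(\gamma,b_j)\quad\mbox{for every loop }\gamma .
\end{equation}

\noindent{\bf Step 2.} We choose the perturbation. The images of
$b_1,\dots,b_m$ are covered by at most $2mL/s=\kappa s^{-2}$ balls of
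radius $s$. Lemma \ref{avoid} gives $t$ with $h_t>3s$ on all these
images. Let $\psi$ and $W$ be given by Lemmas \ref{retract} and
\ref{bump}, and put $\tilde g=e^{2W}g$. Then
\begin{equation}\label{tilde}
\ell_{\tilde g}(b_j)=\ell(b_j),\qquad
\ell_{\tilde g}(\gamma)\geq\ell(\gamma)+\int_\gamma W
\quad\mbox{for every loop }\gamma,
\end{equation}
where the integral is taken with respect to arc length. Choose
$\mathcal{U}$ so small that each $g'\in\mathcal{U}$ satisfies
$\frac12\ell\leq\ell_{g'}\leq2\ell$ and
\begin{equation}\label{U}
|\ell_{g'}(\gamma)-\ell_{\tilde g}(\gamma)|\leq\mu D/2
\quad\mbox{whenever }\ell(\gamma)\leq4L .
\end{equation}

\noindent{\bf Step 3.} We minimize again. Fix $g'\in\mathcal{U}$ and
$j$, and write $b=b_j$. By Lemma \ref{exloop}, the functional
$$\ell_{g'}(\cdot)+2\mu\Psi(\cdot),\qquad\mbox{where }
\Psi(c)=\Delta(\psi\circ c,\psi\circ b),$$
has a minimizer $\gamma$ of constant speed. Comparison with $b$ gives
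\begin{equation}\label{comp}
\ell_{g'}(\gamma)+2\mu\Psi(\gamma)\leq\ell_{g'}(b)\leq2L .
\end{equation}
So $\ell(\gamma)\leq4L$, and (\ref{sweep}), applied to $\gamma$ and
$b$, yields $\Delta(\gamma,b)\leq\Psi(\gamma)+D$. Using
(\ref{tilde})--(\ref{comp}) and then (\ref{ek}), we obtain
$$\ell(\gamma)+\int_\gamma W+2\mu\Psi(\gamma)\ \leq\ \ell(b)+\mu D\
\leq\ \ell(\gamma)+\mu\Psi(\gamma)+2\mu D .$$
Consequently
\begin{equation}\label{key}
\int_\gamma W+\mu\Psi(\gamma)\leq2\mu D<\lambda s/\Lambda .
\end{equation}
In particular $\Psi(\gamma)\leq2D$, and
\begin{equation}\label{dist}
\Delta(\gamma,c_j)\leq3D+\frac L\mu
=\frac{15C_1L}{s}+\frac{15\Lambda C_1C_2L^2}{\epsilon s^{r+2}}
\leq C\epsilon^{-1}m^{r+2}L^{r+4}.
\end{equation}

\noindent{\bf Step 4.} We remove the penalty. If
$\ell(\gamma)<s/\Lambda$, let $\gamma_j$ be the constant loop at
$\gamma(0)$. Since $s\leq\rho_1$, (\ref{near}) shows that this changes
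(\ref{dist}) only by a constant.

Suppose now that $\ell(\gamma)\geq s/\Lambda$. If $\gamma$ met
$\{h_t\leq s\}$, the arc of $\gamma$ of length $s/\Lambda$ starting at
such a point would lie in $\{h_t\leq2s\}$. Then
$\int_\gamma W\geq\lambda s/\Lambda$, contrary to (\ref{key}). So
$\gamma$ lies in the open set $O=\{h_t>s\}$. Any loop $\gamma'$
uniformly close enough to $\gamma$ is joined to it by a Lipschitz
homotopy in $O$. By Lemma \ref{retract}(2), the image of this homotopy
under $\psi$ has area zero. Therefore $\Psi(\gamma')=\Psi(\gamma)$, and
the minimality of $\gamma$ gives
$\ell_{g'}(\gamma)\leq\ell_{g'}(\gamma')$. A nonconstant local
minimizer of length with constant speed is a closed geodesic, so we may
take $\gamma_j=\gamma$. \hfill$\Box$

\begin{lemma}\label{closek}
Let $0<\epsilon\leq1$ and $V\geq1$, and let $T_0\in\I_k$ be a cycle of
mass at most $V$. There are a smooth function $W$ with
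$\|W\|_{C^r}\leq\epsilon$ and a $C^0$-open set $\mathcal{U}\subset\G^2$
containing $e^{2W}g$ with the following property. For each
$g'\in\mathcal{U}$ there is a cycle $T$, zero or stable for $g'$, such
that
$$\Ms(T)\leq4V,\qquad \Fill(T-T_0)\leq C_4\,\epsilon^{-1}V^{r+2k+2}.$$
\end{lemma}

\noindent{\bf Proof.} Set
$$s=\frac{\theta\kappa}{2^kV},\qquad \lambda=\frac{\epsilon s^r}{C_2},\qquad
D=\frac{5C_1V}{s^k},\qquad \mu=\frac{\theta\lambda(s/\Lambda)^k}{3D}.$$
Then $s\leq\rho_2$ and
\begin{equation}\label{small}
\mu\leq2\mu C_1s^{-k-1}\leq s^{k-1}\leq1 .
\end{equation}

\noindent{\bf Step 1.} Apply Lemma \ref{excycle} with the metric $g$
and the identity map, and let $(Z,R_0)$ be a minimizer. Comparison with
$(T_0,0)$ gives $\Ms(Z)\leq V$ and $\Fill(Z-T_0)\leq V/\mu$. Comparison
with $(Z+\partial S,R_0+S)$ gives
\begin{equation}\label{ekk}
\Ms(Z)\leq\Ms(Z+\partial S)+\mu\Ms(S)\quad\mbox{for all }S\in\I_{k+1}.
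\end{equation}

\noindent{\bf Step 2.} By (\ref{small}) and (\ref{ekk}), Lemma
\ref{density} applies to $Z$. So a maximal $s$-separated subset of
$\spt Z$ has at most $V/(\theta(s/2)^k)=\kappa s^{-k-1}$ points.
Applying Lemma \ref{avoid} to the projection of $\spt Z$ to $M$, we
find $t$ with $h_t>3s$ on $\spt Z$. Take the corresponding $\psi$ and
$W$, and put $\tilde g=e^{2W}g$. Choose $\mathcal{U}$ so that each
$g'\in\mathcal{U}$ satisfies $\frac12\Ms\leq\Ms_{g'}\leq2\Ms$ on
$\I_k$, and $|\Ms_{g'}-\Ms_{\tilde g}|\leq\mu D/2$ on elements of
$\I_k$ of mass at most $4V$.

\medskip\noindent{\bf Step 3.} For $g'\in\mathcal{U}$, let $(T,R)$
minimize $\Ms_{g'}(T)+2\mu\Ms(R)$ subject to $\partial T=0$ and
$\partial R=\psi_\#(T-Z)$. Comparison with $(Z,0)$ gives
$\Ms_{g'}(T)+2\mu\Ms(R)\leq\Ms_{g'}(Z)\leq 2V$. Hence $\Ms(T)\leq4V$,
and $\Fill(T-Z)\leq\Ms(R)+D$ by (\ref{sweepk}). Since $W=0$ on
$\spt Z$, the choice of $\mathcal{U}$ and (\ref{ekk}) give
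$$\Ms(T)+\int W\,d\|T\|+2\mu\Ms(R)\ \leq\ \Ms(Z)+\mu D\ \leq\
\Ms(T)+\mu\Ms(R)+2\mu D .$$
Consequently
\begin{equation}\label{keyk}
\int W\,d\|T\|+\mu\Ms(R)\leq2\mu D<\theta\lambda(s/\Lambda)^k ,
\end{equation}
and $\Fill(T-T_0)\leq3D+V/\mu\leq C\epsilon^{-1}V^{r+2k+2}$.

\medskip\noindent{\bf Step 4.} For $S\in\I_{k+1}$ the pair
$(T+\partial S,R+\psi_\#S)$ is admissible, so
\begin{equation}\label{last}
\Ms_{g'}(T)\leq\Ms_{g'}(T+\partial S)+2\mu\Ms(\psi_\#S).
\end{equation}
By (\ref{sweepk}) and (\ref{small}), this implies (\ref{almost}). Thus
Lemma \ref{density} applies to $T$, and $\spt T$ is compact. If
$h_t(x)\leq s$ at some $x\in\spt T$, then $W\geq\lambda$ on
$B(x,s/\Lambda)$, and the density bound contradicts (\ref{keyk}). So
$\spt T\subset O=\{h_t>s\}$. If $S$ has compact support in $O$, then
$\psi_\#S$ is an integral $(k+1)$-current with $\mathcal{H}^{k+1}$-null
support, and therefore vanishes. By (\ref{last}), $T$ is zero or
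stable. \hfill$\Box$

\section{Proofs of the main results}

Every nonempty open set $\mathcal{V}\subset\G^r$ contains a smooth
metric $g$. Moreover, there are an integer $2\leq q\leq r$ and
$0<\epsilon\leq1$ such that
\begin{equation}\label{V}
e^{2W}g\in\mathcal{V}\quad\mbox{for all smooth $W$ with }\|W\|_{C^q}\leq\epsilon .
\end{equation}
To show that a set meets $\mathcal{V}$, we shall apply Section 4 to
this $g$, with $q$ in place of $r$.

\medskip\noindent{\bf Proof of Theorem \ref{main}.} For an integer
$a\geq1$, let $\mathcal{O}_a$ be the interior in $\G^r$ of the set of
metrics having a stable contractible closed geodesic $\gamma$ with
$\A_{g_0}(\gamma)>a\,\ell_{g_0}(\gamma)$. We claim that $\mathcal{O}_a$
is dense.

Let $\mathcal{V},g,q,\epsilon$ be as in (\ref{V}). Since $g$ and $g_0$
are bi-Lipschitz equivalent, $(\mathbf{D}_r)$ provides, for any $a'>0$,
a number $L\geq1$ and a contractible loop $c$ with
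$$\ell(c)\leq L,\qquad \A(c)>C_3\epsilon^{-1}L^{q+4}+a'L .$$
Apply Lemma \ref{close} with $m=1$. For $g'\in\mathcal{U}$, the
resulting loop $\gamma$ is contractible, $\A(\gamma)>a'L$, and
$\ell(\gamma)\leq4L$ by Step 3 of the proof. In particular $\gamma$ is
not constant, so it is a stable closed geodesic. If $a'$ is large in
terms of $a$, $g$ and $g_0$, then the nonempty open set
$\mathcal{U}\cap\mathcal{V}$ lies in $\mathcal{O}_a$. This proves the
claim.

Up to orientation and shift of parameter, the contractible closed
geodesics with a given image are the iterates of the shortest one among
them. The $j$-th iterate of a loop $\gamma$ has filling area at most
$j\A_{g_0}(\gamma)$. So the ratio $\A_{g_0}/\ell_{g_0}$ is bounded on
any family of contractible closed geodesics with finitely many images.
Hence each metric in the residual set $\bigcap_a\mathcal{O}_a$ has
infinitely many geometrically distinct stable contractible closed
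geodesics.

Now assume $(\mathbf{L})$. In case (1), choose $L_i\geq i$ with
$F(L_i)\geq L_i^{i^2}$, and put $m_i=\lceil L_i^{\,i}\rceil$. In case
(2), choose $\eta>0$ and $L_i\geq i$ with $F(L_i)\geq e^{\eta L_i}$, and
put $m_i=\lceil e^{\eta L_i/(r+4)}\rceil$. In both cases
\begin{equation}\label{room}
m_i^{q+3}L_i^{q+4}/F(L_i)\to0\quad\mbox{for every integer }2\leq q\leq r .
\end{equation}
Let $K(g)\geq1$ be the least $K$ with $K^{-2}g_0\leq g\leq K^2g_0$. Let
$\mathcal{P}_a$ be the interior of the set of $g'\in\G^r$ such that
$$N_{g'}\big(8\beta K(g')L_i\big)\geq m_i/L_i^2\quad\mbox{for some }i\geq a .$$
Every metric in $\bigcap_a\mathcal{P}_a$ has the asserted growth, so it
remains to show that $\mathcal{P}_a$ is dense.

Take a nonempty open set $\mathcal{V}$ and a smooth $g\in\mathcal{V}$.
Shrink $\mathcal{V}$ around $g$ so that, for all $g'\in\mathcal{V}$, we
have $K(g)\leq2K(g')$ and every closed geodesic of $g'$ has length at
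least a fixed $\ell_0>0$. This is possible because unit speed geodesics
of $C^1$-close metrics have uniformly bounded acceleration in a fixed
finite atlas. Choose $q$ and $\epsilon$ as in (\ref{V}), and put
$$L=2\beta K(g)L_i,\qquad \Theta=C_3\epsilon^{-1}m_i^{q+2}L^{q+4}.$$
There is a contractible loop of $g_0$-length at most $L_i$ whose
$g$-filling area is at least $F(L_i)/(2K(g)^2)$. By $(\mathbf{L})$, it
contracts through loops of $g$-length at most $L$. By (\ref{near}), the
filling area varies continuously along this contraction. For large $i$,
(\ref{room}) therefore gives contractible loops $c_1,\dots,c_{m_i}$ of
length at most $L$ with $\A(c_j)=3j\Theta$.

Apply Lemma \ref{close} to these loops, and let
$g'\in\mathcal{U}\cap\mathcal{V}$. Then
$|\A(\gamma_j)-3j\Theta|\leq\Theta$. So the $\gamma_j$ are stable
contractible closed geodesics with distinct filling areas, and their
$g'$-lengths are at most $2L\leq8\beta K(g')L_i$. At most $4L/\ell_0$
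of them share an image. For large $i$ they have at least
$m_i\ell_0/(4L)\geq m_i/L_i^2$ distinct images. Thus
$\mathcal{U}\cap\mathcal{V}\subset\mathcal{P}_a$. \hfill$\Box$

\medskip\noindent{\bf Proof of Corollary \ref{sol}.} Choose a metric on
$M_A$ whose lift to $X=\R^{n-1}\times\R$ has the form
$\langle Q(z)dx,dx\rangle+dz^2$. Along a geodesic the momentum
$p=Q(z)\dot x$ is constant. If the geodesic is closed in $X$, then
$$\int\langle Q(z)\dot x,\dot x\rangle=\Big\langle p,\int\dot x\Big\rangle=0 .$$
So $\dot x=0$. Then $\dot z$ is constant, hence zero. Thus this metric
has no contractible closed geodesic.

Birkhoff's curve shortening process deforms a loop without increasing
its length, and either the lengths tend to zero or a subsequence
converges to a closed geodesic (see \cite{Kl}). For contractible loops
in our metric the second alternative is excluded, so $(\mathbf{L})$
holds. The Dehn function is exponential by \cite{BG}. Theorem
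\ref{main} now gives all the assertions. \hfill$\Box$

\medskip\noindent{\bf Proof of Theorem \ref{cycles}.} Fix an integer
$a\geq1$. It suffices to find, in any nonempty open set
$\mathcal{V}\subset\G^\infty$, a nonempty open set of metrics having a
stable cycle with connected support of $g_0$-diameter greater than $a$.
Choose $g,q,\epsilon$ as in (\ref{V}).

There is $K_a$ such that $\Fill(T)\leq K_a\Ms(T)$ for all integral
$k$-cycles whose support has $g_0$-diameter at most $a$. Indeed, after
a deck transformation the support lies in a fixed compact set. The
deformation theorem writes $T=T'+\partial S$, where $T'$ is a
simplicial cycle in a fixed finite subcomplex of a triangulation of
$X$, and $\Ms(T')+\Ms(S)$ is at most a constant times $\Ms(T)$. These
simplicial cycles form a free abelian group of finite rank. Each
element of a basis bounds because $H_k(X;\Z)=0$, and the linear
estimate follows.

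By hypothesis there are $V\geq1$ and a compactly supported cycle $T_0$
with $\Ms(T_0)\leq V$ and
$\Fill(T_0)>C_4\epsilon^{-1}V^{q+2k+2}+4K_aV$. For
$g'\in\mathcal{U}\cap\mathcal{V}$, Lemma \ref{closek} gives a stable
cycle $T$ with $\Fill(T)>K_a\Ms(T)$.

The restriction of $T$ to a nonempty relatively open and closed subset
of $\spt T$ is again a stable cycle. By the monotonicity formula, its
mass is bounded below by a positive constant depending only on $g'$.
Hence $\spt T$ has finitely many components, and $T$ is a finite sum of
stable cycles with disjoint connected supports. If all of these had
diameter at most $a$, we would get $\Fill(T)\leq K_a\Ms(T)$. So one of
them has diameter greater than $a$. \hfill$\Box$

\begin{remark}\rm
All our perturbations are conformal. Theorem \ref{main} with
$r=\infty$ and Theorem \ref{cycles} therefore hold, with the same
proofs, within each conformal class of smooth metrics.
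\end{remark}

\begin{remark}\label{example}\rm
The group $\mathrm{Sol}_{2k+1}$ is the manifold
$\{(x,z)\in\R^{k+1}\times\R^{k+1}:\sum z_i=0\}$ with the metric
$\sum e^{2z_i}dx_i^2+|dz|^2$. It has cocompact lattices. The
superpolynomial growth of its function $F_k$ is known (see
\cite{Gr,Yo}), and we recall the reason.

For $a\geq1$, let $z^i$ have $i$-th coordinate $ka$ and all other
coordinates $-a$. For each proper face $\sigma$ of the cube
$[0,e^a]^{k+1}$, form the product of $\sigma$ with the convex hull of
those $z^i$ for which $x_i$ is constant on $\sigma$. Suitably oriented,
these products form a $k$-cycle which projects to the boundary of the
cube. On each product, $z_j=-a$ for every free coordinate $x_j$, so the
cycle has mass at most $Ca^k$. The closed form
$dx_1\wedge\dots\wedge dx_{k+1}$ has comass one, so the filling volume
is at least $e^{(k+1)a}$. Thus Theorem \ref{cycles} applies.

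The homogeneous metric itself has no nonzero compactly supported
stationary $k$-cycle. Since $\partial_{x_i}$ is a Killing field, the
divergence of $x_i\partial_{x_i}$ along a plane is the squared length
of the projection of $\partial_{x_i}/|\partial_{x_i}|$ to that plane.
So almost all tangent planes of a stationary cycle are tangent to the
flats $\{x=\mathrm{const}\}$. Along such planes
$\sum z_i\partial_{z_i}$ has divergence $k$, which forces the mass to
vanish.
\end{remark}

\section{Appendix}

\noindent{\bf Proof of Lemma \ref{density}.} Take $\rho_2$ so small
that the exponential maps of $(X,g)$ are $2$-bi-Lipschitz on balls of
radius $2\rho_2$. Fix $x\in\spt T$. Let $T_\varrho$ be the restriction
of $T$ to $B(x,\varrho)$, and put $v(\varrho)=\Ms(T_\varrho)>0$.

By slicing, for almost every $\varrho\leq\rho_2$ the current
$T_\varrho$ is integral and $\Ms(\partial T_\varrho)\leq v'(\varrho)$.
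The Euclidean isoperimetric inequality, followed by retraction onto the
closed ball, gives an integral current $Y$ supported in
$\overline{B(x,\varrho)}$ with
$$\partial Y=\partial T_\varrho,\qquad \Ms(Y)\leq Cv'(\varrho)^{k/(k-1)}.$$
The cone $S$ over $Y-T_\varrho$ with vertex $x$ satisfies
$\partial S=Y-T_\varrho$ and $\Ms(S)\leq C_5\varrho(v(\varrho)+\Ms(Y))$.
Since $T+\partial S=(T-T_\varrho)+Y$, inequality (\ref{almost}) gives
$\Ms_{g'}(T_\varrho)\leq\Ms_{g'}(Y)+\Ms(S)$. Hence
$$\tfrac12v(\varrho)\leq2\Ms(Y)+C_5\varrho\,(v(\varrho)+\Ms(Y)).$$
Decrease $\rho_2$ so that $C_5\rho_2\leq\frac14$. Then
$v\leq9\Ms(Y)\leq C(v')^{k/(k-1)}$, so $(v^{1/k})'\geq1/C$ almost
everywhere on $(0,\rho_2)$. As $v$ is nondecreasing, integration gives
$v(\varrho)\geq\theta\varrho^k$.

Finally, $T$ has finite mass, so every $2\rho_2$-separated subset of
$\spt T$ is finite. Thus $\spt T$ is bounded, and hence compact.
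\hfill$\Box$

\end{document}
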